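# A complete description of Schauder bases of exponentials in $L^p(-\pi,\pi)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$ we characterize the sets $\Lambda\subset\mathbb C$ for which $\{e^{i\lambda t}\}_{\lambda\in\Lambda}$ is, in some order, a Schauder basis of $L^p(-\pi,\pi)$. The criterion is a single inequality for the generating function. If any order works, then ordering by $|\lambda|$ works, and the expansions then converge almost everywhere. We also show that Kadec's theorem has no analogue for $p>2$, and that conditional bases of $L^2$ appear immediately beyond Kadec's constant $1/4$.

## 1. Introduction

Let $I=(-\pi,\pi)$, $e_z(t)=e^{izt}$ on $I$, and $E(\Lambda)=\{e_\lambda\}_{\lambda\in\Lambda}$. Nonharmonic Fourier analysis has two basic questions, both going back to Paley and Wiener. When can every $f\in L^p(I)$ be approximated by combinations of $E(\Lambda)$? When does every $f$ have a unique convergent expansion $\sum c_\lambda e_\lambda$?

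Khabibullin [1] gives a criterion for the first property, for arbitrary complex $\Lambda$, accurate up to one or two exponentials. We give an exact criterion for the second.

### Previous results

* *Unconditional* bases of $L^2(I)$ were characterized by Pavlov, Hruščëv and Nikolskii [2], and for unrestricted complex $\Lambda$ by Minkin [3]. For real $\Lambda$ the conditions are separation and $|G(\cdot+i)|^2\in A_2$, where $G$ is the generating function, of type $\pi$. Kadec [4] proved that $\sup|\lambda_n-n|<1/4$ suffices for real $\lambda_n$.
* Lyubarskii and Seip [5] characterized complete interpolating sequences in the $L^p$ Paley–Wiener spaces. For $p\neq2$ this is a different problem.
* For *Schauder* bases of $L^p(I)$ there are sufficient conditions for special classes of generating functions and perturbations, notably those of Sedletskii [6].
* Whether every exponential Schauder basis of $L^2(I)$ is a Riesz basis was a long-standing question [7]. Semenov [8] recently constructed a counterexample.

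To my knowledge, no necessary and sufficient condition for the Schauder basis property was known for any $p$, even for $p=2$ and real $\Lambda$.

### New results

Throughout, $1<p<\infty$ and $1/p+1/q=1$. Functions on $I$ are extended by zero. We write
$$\langle f,g\rangle=\int fg,\qquad \hat g(z)=\int g(t)e^{izt}dt,\qquad \|\hat g\|_{\mathcal FL^q}=\|g\|_{L^q(\mathbb R)}.$$
For $z=x+iy$ put
$$Y=Y(z)=1+|y|,\qquad z^*=x+iY,\qquad d(z)=\operatorname{dist}(z,\Lambda).$$

A *generating function* of $\Lambda$ is an entire function whose zeros are simple and are exactly the points of $\Lambda$, and which has the form $G(z)=(z-\lambda_0)\hat g(z)$ with $\lambda_0\in\Lambda$ and $g\in L^q(I)$.

**Theorem 1.** *For $\Lambda\subset\mathbb C$ and $1<p<\infty$ the following are equivalent.*

*(a) $E(\Lambda)$ is a Schauder basis of $L^p(I)$ in some enumeration.*

*(b) $\Lambda$ has no finite limit point, and $E(\Lambda)$ is a Schauder basis of $L^p(I)$ in every enumeration with $|\lambda_1|\le|\lambda_2|\le\cdots$.*

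*(c) $\Lambda$ has a generating function $G$ such that, for some $C$ and all $z\in\mathbb C$,*
$$d(z)\,\Big\|\frac{G(\xi)}{\xi-z^*}\Big\|_{\mathcal FL^q}\le C\,Y^{1/p}e^{-\pi|y|}\,|G(z)|.\tag{S}$$

*(d) $E(\Lambda)$ is complete and minimal in $L^p(I)$, and for $z\notin\Lambda$ the map $e_\lambda\mapsto e_\lambda/(\lambda-z)$ extends to an operator of norm at most $C/d(z)$.*

Condition (S) forces $G$ to have type $\pi$ in both half-planes. By the factorization of Cartwright functions [9], $G$ is then a constant multiple of $\lim_{r\to\infty}\prod_{|\lambda|<r}(1-z/\lambda)$, with the factor $z$ if $\lambda=0$. So (S) is a condition on $\Lambda$ alone. For $p=2$ it reads
$$\int_{\mathbb R}\frac{|G(\xi)|^2\,d\xi}{1+|\xi-z|^2}\le C\,(1+|y|)\,e^{-2\pi|y|}\,\frac{|G(z)|^2}{d(z)^2}.$$

Let $\Pi_y(x)=y/(\pi(x^2+y^2))$ be the Poisson kernel.

**Corollary 2.** *Let $\Lambda\subset\mathbb R$. Then $E(\Lambda)$ is a Schauder basis of $L^2(I)$ in some order if and only if $\Lambda$ is separated and relatively dense, and has a generating function $G$, real on $\mathbb R$ and of exponential type exactly $\pi$, with*
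$$\Pi_y*|G|^2\le C\exp\big(\Pi_y*\log|G|^2\big)\qquad(y\ge1).$$

Thus Schauder bases correspond to the invariant $A_\infty$ condition (see [10]) as Riesz bases correspond to $A_2$.

Let $\sigma_rf(t)=\int_If(s)\frac{\sin r(t-s)}{\pi(t-s)}ds$ be the ordinary Fourier partial integral.

**Corollary 3.** *(i) Let $E(\Lambda)$ be a basis of $L^p(I)$, ordered by modulus, with partial sums $S_N$. For every $f\in L^p(I)$, $S_Nf-\sigma_{|\lambda_N|}f\to0$ uniformly on compact subsets of $I$, and $S_Nf\to f$ almost everywhere.*

*(ii) The set of $p\in(1,\infty)$ for which $E(\Lambda)$ is a basis in some order is an interval with no smallest element. In particular, every exponential Riesz basis is a basis of $L^p(I)$ for all $p<2$ close to $2$.*

**Theorem 4.** *Consider real sequences $\Lambda=(\lambda_n)_{n\in\mathbb Z}$, and let $\delta(\Lambda)=\sup|\lambda_n-n|$.*

*(i) If $1<p\le2$ and $\delta(\Lambda)<1/(2q)$, then $E(\Lambda)$ is a basis of $L^p(I)$. The constant is sharp.*

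*(ii) There are $\Lambda$ with arbitrarily small $\delta(\Lambda)$ such that $E(\Lambda)$ is not a basis of $L^p(I)$ for any $p>2$, in any order.*

*(iii) For every $\delta>1/4$ there is $\Lambda$ with $\delta(\Lambda)<\delta$ such that $E(\Lambda)$ is a Schauder basis of $L^2(I)$ but not a Riesz basis.*

By Kadec's theorem, the constant $1/4$ in (iii) cannot be lowered. The constant and the extremal example in (i) are Levinson's [11]. I include (i) for contrast with (ii) and make no priority claim for it.

### Method

Writing partial sums as contour integrals of a resolvent is classical. There are two further ingredients. Lemma 6 extracts a resolvent bound from a basis in an *unknown* order. Proposition 9 shows that the dyadic pieces of the contour, each bounded by (S), can be summed without a logarithmic loss. For comparison, Nikolski and Treil [12] showed that linear resolvent growth of a rank-one perturbation of a unitary operator does not imply similarity to a normal operator.

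## 2. The resolvent

Let $G=(z-\lambda_0)\hat g$ with $0\ne g\in L^q(I)$. For $z\in\mathbb C$ define
$$k_z^+(t)=ie^{-izt}\mathbf 1_{t<0},\qquad k_z^-(t)=-ie^{-izt}\mathbf 1_{t>0},\qquad \gamma_z^\pm=g+(z-\lambda_0)\,k_z^\pm*g,$$
$$V_z^\pm f(t)=i\int_{\mp\pi}^te^{iz(t-s)}f(s)\,ds\qquad(t\in I).$$
These depend analytically on $z$. When the sign is omitted, it is $+$ for $y\ge0$ and $-$ for $y<0$. With this convention, on $L^p(I)$,
$$\|V_z\|\lesssim 1/Y,\qquad \|e_z\|_p\asymp e^{\pi|y|}Y^{-1/p}.$$

For $y\ne0$ we have $\|k_z\|_1=1/|y|$, $\hat k_z(\xi)=1/(\xi-z)$ and $\hat\gamma_z(\xi)=G(\xi)/(\xi-z)$. Put
$$b(z)=\|\gamma_z\|_{L^q(\mathbb R)}\quad(y\neq0),\qquad \beta(z)=b(z^*),\qquad H(z)=e^{-\pi|y|}|G(z)|.$$
Then (S) says that $d\,\beta\lesssim Y^{1/p}H$.

For nonreal $z,w$, taking Fourier transforms gives
$$\gamma_z=\gamma_w+(z-w)k_z*\gamma_w,\qquad\text{so}\qquad b(z)\le\Big(1+\frac{|z-w|}{|y|}\Big)b(w).\tag{1}$$
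We use three consequences freely:

* $b(z)\asymp\beta(z)$ for $|y|\ge1$;
* $\beta(z)\asymp\beta(w)$ when $|z-w|\lesssim Y(z)\asymp Y(w)$;
* $\beta(z)\ge b(i)/(1+|z|)$.

Directly from the definitions,
$$\gamma_z^+=0\text{ on }(\pi,\infty),\qquad\gamma_z^-=0\text{ on }(-\infty,-\pi),\qquad\gamma_z^+(t)-\gamma_z^-(t)=iG(z)e^{-izt}.\tag{2}$$
Subtracting from $\hat\gamma_z$ the contribution of the exponential tail, and continuing analytically, we get
$$\langle e_\zeta,\gamma_z^\pm\rangle=\frac{G(\zeta)-G(z)e^{\mp i\pi(\zeta-z)}}{\zeta-z}\qquad(\zeta,z\in\mathbb C).\tag{3}$$

Every complete and minimal $E(\Lambda)$ has a generating function. Indeed, take $g$ to be the biorthogonal element corresponding to $\lambda_0$. If $G$ had an extra or multiple zero $\mu$, then by (3) the nonzero function $\gamma_\mu\mathbf 1_I$ would annihilate $E(\Lambda)$.

For a generating function $G$, define
$$R(z)f=V_z^\pm f-\frac{\langle f,\gamma_z^\pm\rangle}{G(z)}\,e_z.\tag{4}$$
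Since $(V_z^+-V_z^-)f=i\langle f,e_{-z}\rangle e_z$, formula (2) shows that the choice of sign is immaterial. We have
$$V_z^\pm e_\zeta=\frac{e_\zeta-e^{\mp i\pi(\zeta-z)}e_z}{\zeta-z},$$
so (3) gives $R(z)e_\lambda=e_\lambda/(\lambda-z)$ for $\lambda\in\Lambda$. The function $R$ is meromorphic, with residue $-P_\lambda$ at $\lambda$, where
$$P_\lambda f=\frac{\langle f,\gamma_\lambda\rangle}{G'(\lambda)}e_\lambda,\qquad P_\lambda e_\mu=\delta_{\lambda\mu}e_\lambda\quad(\lambda,\mu\in\Lambda).$$

**Lemma 5.** *For all $z\in\mathbb C$, $\ \beta(z)\asymp\|\gamma_z\|_{L^q(I)}+Y^{-1/q}H(z)$.*

*Proof.* By (3),
$$\frac{G(\xi)}{\xi-z^*}=\Big(1+\frac{z^*-z}{\xi-z^*}\Big)\widehat{\mathbf 1_I\gamma_z}(\xi)+G(z)e^{\pm i\pi z}\frac{e^{\mp i\pi\xi}}{\xi-z^*}.$$
Since $|z^*-z|\le2Y$, $\|k_{z^*}\|_1=1/Y$ and $\|k_{z^*}\|_q\asymp Y^{-1/q}$, this proves "$\lesssim$".

For $|y|\ge1$ the converse holds because (2) gives $b(z)^q=\|\gamma_z\|_{L^q(I)}^q+H(z)^q/(q|y|)$. For $\operatorname{Im}w>0$, identity (1) continues analytically to all $z$ in the form
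$$\gamma_z^+(t)=\gamma_w(t)+i(z-w)\int_t^\pi e^{iz(s-t)}\gamma_w(s)\,ds\qquad(t<\pi).\tag{5}$$
For $|y|\le1$, take $w=z^*$ to get $\|\gamma_z^+\|_{L^q(-\pi-1,\pi)}\lesssim\beta(z)$. By (2), this also bounds $|G(z)|$ and $\|\gamma_z^-\|_{L^q(I)}$. ∎

## 3. Necessity

**Lemma 6.** *Let $(x_n)$ be a Schauder basis of a Banach space, whose partial sum operators satisfy $\|S_n\|\le K$. Let $T$ be a bounded operator with $Tx_n=\mu_nx_n$. If $T-V$ has rank at most one, then*
$$\|T\|\le11K^2\big(\|V\|+\sup_n|\mu_n|\big).$$

*Proof.* Write $T-V=\varphi(\cdot)u$ with $\|u\|=1$. Since $T$ commutes with $S_m$, we have $S_mT(1-S_m)=(1-S_m)TS_m=0$. Hence for every $m\ge0$, with $S_0=0$,
$$\|S_mu\|\,\|\varphi\circ(1-S_m)\|\le2K^2\|V\|,\qquad\|(1-S_m)u\|\,\|\varphi\circ S_m\|\le2K^2\|V\|.$$

Let $n$ be the first index with $\|S_nu\|\ge1/2$. Then $\|(1-S_{n-1})u\|\ge1/2$. So both $\varphi\circ(1-S_n)$ and $\varphi\circ S_{n-1}$ have norm at most $4K^2\|V\|$.

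For $P=S_n-S_{n-1}$ we have $(T-V)P=(\mu_n-V)P$, so $\|\varphi\circ P\|\le2K(|\mu_n|+\|V\|)$. Adding the three pieces bounds $\|\varphi\|=\|T-V\|$. ∎

**Proof of (b)⇒(a)⇒(d)⇒(c).** The first implication is trivial. Under (a) or (d) there is a generating function, and
$$\|R(z)\|\lesssim\frac1Y+\frac1{d(z)}.\tag{6}$$
Under (a) this follows from Lemma 6 and (4). Under (d) it is immediate.

We claim that (6) implies $d(z)\lesssim Y$. Let $x\in\mathbb R$ and $d(x)=2r>0$. On the circle $|\zeta-x|=r$ we have
$$|(\zeta-x)^2-r^2|=2r|\operatorname{Im}\zeta|,\qquad |\operatorname{Im}\zeta|\,\|R(\zeta)\|\lesssim1.$$
The maximum principle for $((\zeta-x)^2-r^2)R(\zeta)$ gives $\|R(x)\|\lesssim1/r$.

On the other hand, $V_x$ is isometrically conjugate to $V_0$. By (4), $\|R(x)\|$ is therefore at least the distance from $V_0$ to the operators of rank at most one, which is positive. So $r\lesssim1$, and the claim follows.

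Now (6) gives (d). By (4),
$$\frac{\|\gamma_z\|_{L^q(I)}\|e_z\|_p}{|G(z)|}\le\|R(z)\|+\|V_z\|\lesssim\frac1{d(z)},$$
that is, $\|\gamma_z\|_{L^q(I)}\lesssim Y^{1/p}H/d$. Also $Y^{-1/q}H\lesssim Y^{1/p}H/d$, by the claim. Lemma 5 now gives (S). ∎

## 4. Condition (S) improves itself

In Sections 4–6 we assume (c). In Sections 4 and 5, all constants depend only on $p$ and the constant in (S).

By (S) and Lemma 5,
$$\frac{d(z)}{Y}\,Y^{1/q}\beta(z)\lesssim H(z)\lesssim Y^{1/q}\beta(z).\tag{7}$$

**Separation.** Let $\lambda\in\Lambda$ and $M=Y(\lambda)^{1/q-1}\beta(\lambda)$. Consider $G(z)e^{\pm i\pi z}/(z-\lambda)$, with the sign of $\operatorname{Im}\lambda$. By (7) and the maximum principle, it is $O(M)$ on the disc $|z-\lambda|\le Y(\lambda)/2$. By (7) again, its modulus at $\lambda$ is $\gtrsim M$. By Schwarz's lemma it has no zero within distance $cY(\lambda)$ of $\lambda$.

We can therefore fix $\kappa\in(0,1/100)$ such that the discs $|z-\lambda|\le10\kappa Y(\lambda)$ are disjoint. Let
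$$D_\lambda=\{|z-\lambda|<\kappa Y(\lambda)\},$$
and call $z$ *good* if it lies in no $D_\lambda$. At good points $d(z)\gtrsim Y$, so
$$H(z)\asymp Y^{1/q}\beta(z)\qquad(z\text{ good}).\tag{8}$$

At least half of any segment $[x,x+\eta]+i\eta$ with $\eta\ge1$ is good. Indeed, a disc $D_\lambda$ of radius $\rho$ that meets the segment covers at most $2\rho$ of it, while its tenfold enlargement covers at least $9\rho$. Consequently
$$\eta^{2/q}\,b(x+i\eta)^2\lesssim\frac1\eta\int_x^{x+\eta}H(\xi+i\eta)^2d\xi.\tag{9}$$

**Two elementary facts.** First, for $1<s<\infty$ with conjugate exponent $s'$,
$$\sum_{l\ge0}\Big(2^{l/s'}\int_0^\infty|F(t)|e^{-2^lt}dt\Big)^s\lesssim\|F\|_s^s.\tag{10}$$
To see this, fix $0<a<1/s'$. By Hölder's inequality the $l$-th term is $\lesssim\int|F|^s(2^lt)^{as}e^{-2^lt}dt$, and $\sum_l(2^lt)^{as}e^{-2^lt}\lesssim1$.

Second, suppose nonnegative numbers satisfy $\sum_{l\le m}c_l\le Cc_m$ for all $m$, with $C>1$. Then
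$$c_l\le C(1-1/C)^{m-l}c_m\qquad(l\le m),\tag{11}$$
because each partial sum is at most $1-1/C$ times the next. The same holds for tails, with the order reversed.

Fix $x_0\in\mathbb R$, and put $w_j=x_0+i2^j$ and $b_j=b(w_j)$ for $j\ge0$. Below, $\varepsilon\in(0,1)$ is a sufficiently small constant, independent of $x_0$.

**Lemma 7.** *For all $j,l\ge0$,*
$$\frac{2^lb_l}{2^l+2^j}\lesssim2^{-\varepsilon|j-l|}b_j.$$

*Proof.* For $\operatorname{Im}w>0$ let $F_w(t)=\gamma_{\bar w}(t-\pi)$. By (1) and (2), $F_w$ is supported in $[0,\infty)$ and
$$\|F_w\|_q\le3b(w),\qquad|\hat F_w(\zeta)|=\frac{H(\zeta)}{|\zeta-\bar w|}\quad(\operatorname{Im}\zeta>0).\tag{12}$$
Choose good points $\zeta_l\in[x_0,x_0+2^l]+i2^l$. By (8),
$$2^{l/p}|\hat F_{w_j}(\zeta_l)|\asymp\frac{2^lb_l}{2^l+2^j}.$$
So (10) with $s=q$ gives
$$\sum_{l\ge j}b_l^q\lesssim b_j^q,\qquad\sum_{l\le j}(2^lb_l)^q\lesssim(2^jb_j)^q.$$
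Apply (11) to both. ∎

For $p<2$ we need a second improvement, along horizontal lines.

**Lemma 8.** *If $q>2$, then for $0\le l\le j$,*
$$\int_{\mathbb R}\frac{2^l\,b(\xi+i2^l)^2}{(\xi-x_0)^2+4^j}\,d\xi\lesssim2^{-\varepsilon(j-l)}b_j^2.$$

*Proof.* Put $B_l(\xi)=2^lb(\xi+i2^l)^2$ and $s=q/2$. Let $w=x+i2^m$ and $l\le m$. By (9), (12) and Plancherel's theorem,
$$2^{-m}(\Pi_{2^m}*B_l)(x)\lesssim2^{l/s'}\int_{\mathbb R}|\hat F_w(\xi+i2^l)|^2d\xi\lesssim2^{l/s'}\int_0^\infty|F_w(t)|^2e^{-2^lt}dt.$$
Applying (10) to $|F_w|^2$, we obtain
$$\Big(\sum_{l\le m}(\Pi_{2^m}*B_l)(x)^s\Big)^{1/s}\lesssim B_m(x)\qquad(x\in\mathbb R).\tag{13}$$

Let $c_l=(\Pi_{2^j}*B_l)(x_0)$. For $m\le j$, convolve (13) with $\Pi_{2^j}$. We have $\Pi_{2^j}*\Pi_{2^m}=\Pi_{2^j+2^m}\ge\frac12\Pi_{2^j}$, so Minkowski's inequality gives $\sum_{l\le m}c_l^s\lesssim c_m^s$.

Also, (13) with $m=j$ gives $c_j\lesssim2^jb_j^2$. By (11), $c_l\lesssim2^{-\varepsilon(j-l)}2^jb_j^2$, which is the assertion. ∎

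## 5. Summing over scales

**Proposition 9.** *Let $|z_j-x_0|\le6\cdot2^j$ and $|\operatorname{Im}z_j|\ge2^{j-1}$, and put $\phi_j=\gamma_{z_j}/b_j$. Then for all finitely supported $(a_j)_{j\ge0}$,*
$$\Big\|\sum a_j\phi_j\Big\|_{L^q(\mathbb R)}\lesssim\|a\|_{\ell^q}.$$

*Proof.* Replacing $G$ by $G(\cdot+x_0)$, we may assume $x_0=0$. By (1), $\|\phi_j\|_q\asymp1$.

Let $\Delta_l$, $l\ge0$, be the usual smooth Littlewood–Paley operators. Their symbols $\chi_l$ sum to $1$. The symbol $\chi_0$ is supported in $|\xi|\le2$. For $l\ge1$ the $\chi_l$ are dilates of one function and are supported in $2^{l-1}\le|\xi|\le2^{l+1}$.

The function $\Delta_l\gamma_{z_j}$ is obtained from $\gamma_{w_l}$ by the Fourier multiplier
$$\chi_l(\xi)\,\frac{\xi-i2^l}{\xi-z_j}.$$
This is the transform of a measure of norm $\lesssim2^l/(2^l+2^j)$. For $l\le j$, factor it as $\chi_l(\xi)(\xi-i2^l)$ times $\hat k_{z_j}$. For $l>j$, factor it as $\chi_l(\xi)(\xi-i2^l)/\xi$ times $1+z_j\hat k_{z_j}$. Lemma 7 now gives
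$$\|\Delta_l\phi_j\|_q\lesssim2^{-\varepsilon|j-l|}.\tag{14}$$

*Case $q\le2$.* The Littlewood–Paley inequality gives $\|\phi\|_q^q\lesssim\sum_l\|\Delta_l\phi\|_q^q$. The proposition follows from (14) and Young's inequality for sequences.

*Case $q>2$.* We show that the functions $u_j=|\phi_j|$ have almost disjoint supports. Let $\mathbb E_l$ denote averaging over the dyadic intervals of length $2^{-l}$. We claim that
$$\|u_j-\mathbb E_lu_j\|_q\lesssim2^{-\varepsilon(l-j)}\quad(l\ge j),\qquad\|\mathbb E_lu_j\|_q\lesssim2^{-\varepsilon(j-l)/2}\quad(0\le l\le j).\tag{15}$$

Let $l\ge j$ and $|h|\le2^{-l}$. Bernstein's inequality and (14) give
$$\|u_j(\cdot+h)-u_j\|_q\le\|\phi_j(\cdot+h)-\phi_j\|_q\lesssim\sum_m\min(1,2^{m-l})\,2^{-\varepsilon|m-j|}\lesssim2^{-\varepsilon(l-j)}.$$
Averaging over $h$ proves the first estimate in (15).

For the second we may assume $l\le j-2$. Put $z=z_j$ and $\zeta=\xi+i2^l$, so that $|\zeta-z|^2\asymp\xi^2+4^j$. By (1),
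$$i\int_0^\infty e^{i\zeta s}\gamma_z(t+s)\,ds=(k_\zeta*\gamma_z)(t)=\frac{\gamma_\zeta(t)-\gamma_z(t)}{\zeta-z}.$$
By Plancherel's theorem,
$$W(t):=2^l\int_0^\infty|\gamma_z(t+s)|^2e^{-2^{l+1}s}ds=\frac{2^l}{2\pi}\int_{\mathbb R}|(k_\zeta*\gamma_z)(t)|^2d\xi.$$
Minkowski's inequality in $L^{q/2}$ and Lemma 8 yield
$$\|W\|_{q/2}\lesssim2^l\int_{\mathbb R}\frac{b(\xi+i2^l)^2+b_j^2}{\xi^2+4^j}\,d\xi\lesssim2^{-\varepsilon(j-l)}b_j^2.$$
Since $(\mathbb E_l|\gamma_z|)(t)^2\le e^4\,W(t-2^{-l})$, this proves (15).

Now let $j<k$ and $l=\lfloor(j+k)/2\rfloor$. Use the inequality $|A^{q-1}-B^{q-1}|\lesssim|A-B|(A+B)^{q-2}$, Hölder's inequality and (15):
$$\int u_j^{q-1}u_k\le\int(\mathbb E_lu_j)^{q-1}\,\mathbb E_lu_k+C\|u_j-\mathbb E_lu_j\|_q\lesssim2^{-\varepsilon(k-j)/4}.$$
With $\theta=1/(q-1)$, Hölder's inequality also gives
$$\int u_ju_k^{q-1}\le\Big(\int u_j^{q-1}u_k\Big)^\theta\Big(\int u_k^q\Big)^{1-\theta}.$$
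So for some $\varepsilon'>0$ and *all* $j,k$ we have $\big(\int u_ju_k^{q-1}\big)^{\theta}\lesssim2^{-\varepsilon'|j-k|}$.

Let $U=\sum|a_k|u_k$. Minkowski's inequality in $L^{q-1}(u_j\,dt)$, followed by Hölder's and Young's inequalities, gives
$$\int U^q=\sum_j|a_j|\int U^{q-1}u_j\lesssim\sum_j|a_j|\Big(\sum_k|a_k|2^{-\varepsilon'|j-k|}\Big)^{q-1}\lesssim\|a\|_{\ell^q}^q.\qquad∎$$

We shall use the dual form. For $f\in L^p(I)$ put
$$Q_j(x_0)=\{z:\ |x-x_0|\le2Y,\ 2^j\le Y<2^{j+1}\},\qquad\alpha_j(x_0)=\sup_{z\in Q_j(x_0)}\frac{|\langle f,\gamma_z\rangle|}{\beta(z)}.$$
For $j\ge1$, every $z_j\in Q_j(x_0)$ is admissible in Proposition 9, and $\beta(z_j)\asymp b_j$. For $j=0$, Lemma 5 gives $\alpha_0(x_0)\lesssim\|f\|_p$. By duality,
$$\sum_{j\ge0}\alpha_j(x_0)^p\lesssim\|f\|_p^p\qquad\text{uniformly in }x_0\in\mathbb R.\tag{16}$$

## 6. Sufficiency: (c)⇒(b)

**Completeness.** Suppose $\psi\in L^q(I)$ annihilates $E(\Lambda)$. Then $T=\hat\psi/G$ is entire. At good points, (8) gives
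$$|T(z)|\lesssim\frac1{Y\beta(z)}\lesssim1+|z|.$$
By the maximum principle in the discs $D_\lambda$, $T$ is a polynomial. At the good points $\zeta_l$ from the proof of Lemma 7 we have $|T(\zeta_l)|\lesssim1/(2^lb_l)$, which tends to $0$ by that lemma. So $T=0$ and $\psi=0$.

**Partial sums.** It remains to bound $S_A=\sum_{\lambda\in A}P_\lambda$ uniformly over all $r\ge1$ and all $A$ with
$$\Lambda\cap\{|z|<r\}\subset A\subset\Lambda\cap\{|z|\le r\}.$$
Put
$$\Omega=\Big(\{|z|<r\}\cup\bigcup_{\lambda\in A}D_\lambda\Big)\setminus\bigcup_{\lambda\in\Lambda\setminus A}\overline{D_\lambda},\qquad\Gamma=\partial\Omega.$$
Then $\Omega\cap\Lambda=A$. The contour $\Gamma$ consists of arcs of the circle $|z|=r$ and of those circles $\partial D_\lambda$ that meet it. On $|z|=r$ we have $\big||x|-r\big|\le|y|$. By comparing areas, each $Q_j(\pm r)$ meets $O(1)$ discs $D_\lambda$. It follows that:

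* every point of $\Gamma$ is good and lies in some $Q_j(r)$ or $Q_j(-r)$;
* $\Gamma\cap Q_j(\pm r)$ has length $O(2^j)$;
* $\Omega\cap\mathbb R$ differs from $(-r,r)$ by a set of measure $O(1)$.

By the residue theorem, $S_A=-\frac1{2\pi i}\int_\Gamma R(z)\,dz$. Insert (4), with the sign $+$ in the upper half-plane and $-$ in the lower. By Cauchy's theorem, the integrals of the entire functions $V_z^\pm$ can be moved to $\Omega\cap\mathbb R$. Since $(V_x^+-V_x^-)f=i\langle f,e_{-x}\rangle e_x$, we obtain
$$S_Af=\frac1{2\pi}\int_{\Omega\cap\mathbb R}\langle f,e_{-x}\rangle e_x\,dx+\frac1{2\pi i}\int_\Gamma\frac{\langle f,\gamma_z\rangle}{G(z)}\,e_z\,dz.$$

The first term differs from $\sigma_rf$ by $O(\|f\|_p)$, uniformly on $I$. In the second, (8) gives
$$\Big|\frac{e_z(t)}{G(z)}\Big|\lesssim\frac{e^{-Y(\pi-|t|)}}{Y^{1/q}\beta(z)}.$$
Therefore, for $t\in I$,
$$|S_Af(t)-\sigma_rf(t)|\lesssim\|f\|_p+\sum_{j\ge0}\big(\alpha_j(r)+\alpha_j(-r)\big)\,2^{j/p}e^{-2^j(\pi-|t|)}.\tag{17}$$

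The dual of (10) with $s=q$ says that
$$\Big\|\sum a_j2^{j/p}e^{-2^jt}\Big\|_{L^p(0,\infty)}\lesssim\|a\|_{\ell^p}.$$
By (16), the right side of (17) therefore has $L^p(I)$ norm $\lesssim\|f\|_p$. By M. Riesz's theorem, $\|\sigma_rf\|_p\lesssim\|f\|_p$. So the operators $S_A$ are uniformly bounded, and Theorem 1 is proved. ∎

## 7. Proofs of the corollaries

We use the following observation several times.

**(U)** Let $G$ be a generating function. Let $G_1$ be entire with the same simple zeros, and suppose that $|G_1(z)|\gtrsim(1+|z|)^{-N}e^{\pi|y|}$ outside a family of disjoint discs of bounded radii. Then $G/G_1$ is constant, since it is a polynomial without zeros.

**Proof of Corollary 2.** Suppose (S) holds. By Section 4, $\Lambda$ is separated, and by (7) it is relatively dense. By (8), $G$ has type $\pi$. By (U), applied to $G_1(z)=\overline{G(\bar z)}$, we may take $G$ real on $\mathbb R$.

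Now assume only these necessary properties. Then $e^{i\pi z}G(z)$ is outer in the upper half-plane, so $H^2=\exp(\Pi_y*\log|G|^2)$ there. Plancherel's theorem gives $b^2=(2y)^{-1}\Pi_y*|G|^2$. For $|y|\ge1$ we have $d\asymp Y$. Hence the inequality in the corollary is equivalent to (S) in the region $|y|\ge1$.

It remains to deduce (S) for $|y|<1$. Lemma 5 gives $|G(\zeta)|\lesssim\beta(x)$ for $|\zeta-x|\le5$, and (S) at $x+i$ gives $|G(x+i)|\gtrsim\beta(x)$. Let $Q$ be the monic polynomial with zeros $\Lambda\cap(x-4,x+4)$. Its degree is bounded.

In the disc $|\zeta-x|<4$ the function $G/Q$ has no zeros and is $O(\beta(x))$. Its modulus at $x+i$ is $\gtrsim\beta(x)$. Harnack's inequality and separation give
$$|G(z)|\gtrsim\beta(x)|Q(z)|\gtrsim\beta(z)\,d(z).\qquad∎$$

**Proof of Corollary 3.** (i) By (16) and (17), the operators $S_N-\sigma_{|\lambda_N|}$ are uniformly bounded from $L^p(I)$ to $C(J)$ for each compact $J\subset I$. They tend to zero on finite combinations of $E(\Lambda)$, hence on all of $L^p(I)$. Almost everywhere convergence follows from the Carleson–Hunt theorem, which says that $\sigma_rf\to f$ a.e.

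(ii) By Theorem 1 one ordering serves for all $p$. So the set is an interval, by the Riesz–Thorin theorem.

Suppose $p$ belongs to it, and let $0<1/q-1/s<\varepsilon$. Bernstein's inequality gives $\|\Delta_l\phi\|_s\lesssim2^{l(1/q-1/s)}\|\Delta_l\phi\|_q$. Together with (14), this yields
$$\|\gamma_{z^*}\|_s\lesssim Y^{1/q-1/s}\beta(z).$$
By (5), $g=\gamma^+_{\lambda_0}$ lies in $L^s(I)$. So (c) holds with the exponent $s'<p$ in place of $p$. ∎

## 8. Proof of Theorem 4

**Perturbed lattices.** Let $v$ be real and measurable with $\|v\|_\infty<1/2$. Put
$$\delta_n=\int_{n-1/2}^{n+1/2}v,\qquad\lambda_n=n+\delta_n,$$
$$G(z)=\sin\pi z\prod_{n\in\mathbb Z}\frac{\lambda_n-z}{n-z}\,e^{-n\delta_n/(1+n^2)},$$
$$h(z)=\exp\int_{\mathbb R} v(t)\Big(\frac1{t-z}-\frac t{1+t^2}\Big)dt\qquad(y>0).$$
Then $|\arg h|\le\pi\|v\|_\infty$ and $|h'/h|\lesssim1/y$. In particular, $h$ and $1/h$ grow at most polynomially in $y\ge1$. We claim that
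$$H(z)\asymp|h(z^*)|\,d(z)/Y\qquad(z\in\mathbb C).\tag{18}$$

For $y\ge1$ this follows by summing
$$\log\Big(1+\frac{\delta_n}{n-z}\Big)=\int_{n-1/2}^{n+1/2}\frac{v(t)\,dt}{t-z}+O(|n-z|^{-2}).$$
For $y\le-1$ use symmetry. For $|y|\le1$, compare with the point $x+i$. The factors with $|n-x|>2$ change by $\exp O(|n-x|^{-2})$. The remaining factors, together with $\sin\pi z$, have modulus $\asymp d(z)$. This proves (18).

For $p\le2$, it follows that $E(\Lambda)$ is a basis of $L^p(I)$ provided that
$$\int_{\mathbb R}\frac{|h(\xi+i)|^p}{|\xi-z^*|^p}\,d\xi\lesssim Y^{1-p}|h(z^*)|^p\qquad(z\in\mathbb C).\tag{19}$$
Indeed, (18), (19) and the Hausdorff–Young inequality give (S). Together with the Paley–Wiener theorem, they also show that $G$ is a generating function.

**(i)** Take $v=\lambda_n-n$ on $(n-\frac12,n+\frac12)$, and choose $s>q$ with $s\|v\|_\infty<1/2$. Then $|h|^s\asymp\operatorname{Re}h^s$. A positive harmonic function dominates the Poisson integral of its values on a horizontal line. Hence
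$$\int\frac{|h(\xi+i)|^s}{|\xi-z^*|^2}\,d\xi\lesssim\frac{|h(z^*)|^s}Y.$$
By Hölder's inequality, the left side of (19) is
$$\lesssim\Big(\frac{|h(z^*)|^s}Y\Big)^{p/s}\Big(\int|\xi-z^*|^{-\nu}d\xi\Big)^{1-p/s},\qquad\nu=\frac{p(s-2)}{s-p}.$$
Since $s>q$, we have $\nu>1$, and (19) follows.

For sharpness take $v=-\operatorname{sgn}(t)/(2q)$, so that $|h(z)|=c|z|^{1/q}$. If $E(\Lambda)$ were a basis, then by (U) our $G$ would satisfy (S). Then (7) and (18) would give $b(i2^j)\asymp1$, contradicting Lemma 7.

**(ii)** Let $\psi$ be a real Schwartz function with spectrum in $[-\pi/2,\pi/2]$ whose translates by $4\mathbb Z$ are orthonormal. A dilate of Meyer's scaling function will do. Choose Rudin–Shapiro signs $\epsilon_n$, so that $\big|\sum_{2^l\le n<2^{l+1}}\epsilon_ne^{int}\big|\lesssim2^{l/2}$ for all real $t$. Put
$$F_l(z)=\sum_{2^l\le n<2^{l+1}}\epsilon_n\psi(z-4n),\qquad G(z)=\sin\pi z+\eta\sum_{l\ge1}l^{-2}F_l(z).$$
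The last sum is $O(e^{\pi|y|/2})$.

Given $\delta\in(0,1/2)$, take $\eta>0$ so small that $|G(z)-\sin\pi z|\le\frac12|\sin\pi z|$ outside the discs $|z-n|<\delta$. By Rouché's theorem, $G$ has exactly one zero $\lambda_n$ in each disc and no others. By symmetry these zeros are real.

Suppose $E(\Lambda)$ is a basis of $L^p(I)$ in some order. By Theorem 1 and (U), $G$ satisfies (S), so $b(i2^l)\lesssim2^{-l/q}$. Bernstein's inequality for trigonometric polynomials gives $\|(\xi-i2^l)F_l\|_{\mathcal FL^p}\lesssim2^{3l/2}$. Hence, by orthogonality, Parseval's formula and Hölder's inequality,
$$\eta\,l^{-2}2^l=\int_{\mathbb R} GF_l=\int_{\mathbb R}\frac{G(\xi)}{\xi-i2^l}\,(\xi-i2^l)F_l(\xi)\,d\xi\lesssim2^{-l/q}\,2^{3l/2}.$$
Letting $l\to\infty$ gives $q\ge2$, that is, $p\le2$.

Here $|G|\asymp|\sin\pi z|$ away from the zeros. So for $p>2$ the norm in (S) cannot be replaced by a condition on the size of $G$ alone.

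**(iii)** We use a Cantor-type weight, as Semenov [8] does, but at the critical exponent. Let $\mathcal C$ be the set of nonnegative integers whose base-4 digits are all $0$ or $3$. Put
$$m(x,y)=(1+y+\operatorname{dist}(x,\mathcal C))^{1/2},\qquad\omega(x)=m(x,0).$$

For $0\le k<n$, the set $\mathcal C$ has $2^{n-1-k}$ gaps of length $2\cdot4^k+1$ in $[0,4^n]$. So on this interval the mean of $\omega^{-1}$ is $\gtrsim n2^{-n}$, and the mean of $\omega$ is $\gtrsim2^n$. Thus $\omega\notin A_2$.

For $1\le\rho\le L$, the points of an interval of length $L$ that lie within $\rho$ of $\mathcal C$ have measure $\lesssim(L\rho)^{1/2}$. Fix $\tau\in(1/2,1)$ with $1/(4\tau)<\delta$. Summing over dyadic $\rho$ gives
$$\frac1{2L}\int_{x-L}^{x+L}\omega^{-\tau}\lesssim m(x,L)^{-\tau}\qquad(L>0).\tag{20}$$
Since $\omega\le m(x,L)$ on this interval, $\omega^\tau\in A_2$.

By the Helson–Szegő and Hunt–Muckenhoupt–Wheeden theorems [13], every $A_2$ weight has the form $\exp(u+\tilde v_1)$, where $u\in L^\infty$, $\|v_1\|_\infty<\pi/2$ and $\tilde v_1$ is the conjugate function. Hence there is $v$ with $\|v\|_\infty<1/(4\tau)$ whose function $h$ satisfies
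$$|h(x+iy)|^2\asymp\exp(\Pi_y*\log\omega)(x).$$
The corresponding sequence has $\delta(\Lambda)<\delta$.

Since $\omega(t)\le\omega(x)+|t-x|^{1/2}$, we have $\Pi_y*\omega\lesssim m$. By (20), $\Pi_y*\omega^{-\tau}\lesssim m^{-\tau}$. Jensen's inequality then gives
$$|h(x+iy)|^2\asymp(\Pi_y*\omega)(x)\asymp m(x,y).$$
In particular $|h(\cdot+i)|^2\asymp\omega$, and (19) holds with $p=2$. So $E(\Lambda)$ is a Schauder basis of $L^2(I)$.

By (18), $|G(\cdot+i)|^2\asymp\omega\notin A_2$. By Pavlov's criterion [2], $E(\Lambda)$ is not a Riesz basis. ∎
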